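# A short proof that Gerver's sofa is optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Baek's theorem that Gerver's sofa has the largest area among connected shapes that can move around a right-angled corner in a hallway of unit width. We compare an arbitrary sofa directly with Gerver's, and the comparison reduces to Wirtinger's inequality on an interval of length $\pi/4$. The proof needs no existence theorem for a maximizer, no balanced polygons and no injectivity condition. It also settles the case of equality.

## 1. Introduction

The hallway $L=\{(x,y):0\le\max(x,y)\le1\}$ is the union of the horizontal arm $(-\infty,1]\times[0,1]$ and the vertical arm $[0,1]\times(-\infty,1]$. A *moving sofa* is a nonempty closed connected set $S\subset\mathbb R^2$ for which there is a continuous path $(\Phi_s)_{0\le s\le1}$ of rigid motions such that:

- $\Phi_0$ is a translation and $\Phi_0(S)$ lies in the horizontal arm;
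- $\Phi_s(S)\subset L$ for all $s$;
- $\Phi_1(S)$ lies in the vertical arm.

We write $|S|$ for the area of $S$.

**Theorem.** *Gerver's sofa $G$ is a moving sofa, and every moving sofa $S$ satisfies $|S|\le|G|=2.2195\ldots$. Equality holds only if $S$ is a translate of $G$.*

### Previous results

Moser [M] posed the problem. Hammersley [H] showed that the maximum area lies between $\pi/2+2/\pi$ and $2\sqrt2$. Gerver [G] constructed $G$, and Romik [R] rederived it from differential equations. Kallus and Romik [KR] proved the upper bound $2.37$ by computer. Baek [B1] obtained the bound $1+\pi^2/8$ under an *injectivity condition* on the path of the inner corner of the hallway, and then proved in [B2] that $G$ is optimal. Trela [T] certified by interval arithmetic the geometric properties of $G$ that [B2] uses.

To my knowledge, [B2] is the only previous proof of optimality. It runs to more than a hundred pages and has four parts:

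1. A maximizer is constructed as a limit of balanced polygons.
2. Balancedness is used to show that this maximizer can turn through a full right angle.
3. A differential inequality is derived from the polygons and iterated, which proves the injectivity condition.
4. Under that condition, the area is bounded by a quadratic functional of three convex bodies. This functional is concave by Mamikon's theorem and is maximized at $G$.

### What is new

The proof below drops parts 1 and 3 entirely and replaces the other two.

- **Rotation angle (Section 3).** A large sofa that turns through less than a right angle is improved by an explicit cut and paste. For a certain small $\tau>0$, we lose area at most $\tau^3/3$ and gain $\tau^2/2$.
- **Upper bound (Sections 5 and 6).** The path of the inner corner may backtrack and cross itself. We replace its abscissa by a running maximum started at the middle angle $\pi/4$. With this starting point the first-order error has the favourable sign, and Wirtinger's inequality absorbs the second-order error.

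Several ideas come from earlier work. Supporting hallways and Step 1 of Section 3 are Gerver's. The balance identity (4) is due to Gerver and Romik. From Baek I take the description of a sofa as a convex cap minus a niche, the division of the niche into a core and two tails, the quadratic point of view, and the observation that one corner of a rhombus obstructs further rotation. The final use of Wirtinger's inequality is modelled on Hurwitz's proof of the isoperimetric inequality. No result of [B1] or [B2] is used.

### What is assumed

Besides the calculus of Lipschitz functions we use two facts.

- A planar convex body with support function $h$ has area $\frac12\int_0^{2\pi}(h^2-h'^2)$. This classical formula is Green's theorem for smooth bodies, and it follows in general by mollifying $h$.
- Gerver's four defining equations have the solution quoted in Section 4, and the resulting shape has area $2.2195\ldots$ [G, R]. Of this value the proof uses only $|G|>2.215$.

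That $G$ moves around the corner is Gerver's result. For completeness the appendix proves it by hand.

## 2. Supporting hallways

Put $u_t=(\cos t,\sin t)$ and $v_t=(-\sin t,\cos t)$. Let $R_t$ be the counterclockwise rotation by $t$, and let $H=\mathbb R\times[0,1]$.

A nonempty compact set $S$ has the Lipschitz support function $h(t)=h_S(t)=\max_{z\in S}z\cdot u_t$. Its *corner path* and *inner quadrants* are
$$c(t)=(X(t),Y(t))=(h(t)-1)\,u_t+(h(t+\tfrac\pi2)-1)\,v_t,$$
$$Q_t(S)=\{z:\ (z-c(t))\cdot u_t<0,\ \ (z-c(t))\cdot v_t<0\}.$$

We say that $S$ *fits at angle $t$* if it lies in a translate of $R_tL$. Sliding that translate until both outer walls touch $S$ only shrinks its inner quadrant. Hence $S$ fits at angle $t$ if and only if $S\cap Q_t(S)=\emptyset$, and in that case $S\subset c(t)+R_tL$.

For $0\le t\le\pi/2$ the quadrant $Q_t(S)$ is *downward closed*: with any point it contains all points vertically below it.

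Call $S$ **admissible** if

- it is compact, lies in $H$ and touches the line $y=1$;
- its projection to the $x$-axis is an interval $[x_-,x_+]$;
- it fits at every angle in $[0,\pi/2]$.

The *floor* of an admissible set is the function $n(x)=\min\{y:(x,y)\in S\}$ on $[x_-,x_+]$, extended by $0$ to $\mathbb R$. The region between the $x$-axis and the floor is the *niche*. Put
$$E(f)=\tfrac12\int_0^\pi(f^2-f'^2).$$

**Lemma 1.** *If $S$ is admissible, then*
$$|S|\le E(h)-\int_{\mathbb R}n, \tag{1}$$
*and for $0<t<\pi/2$,*
$$x\cos t+n(x)\sin t\ \ge\ h(t)-1\qquad\text{whenever }x\ge X(t). \tag{2}$$
*In particular $n(X(t))\ge Y(t)$.*

*Proof.* Take the convex hull of $S$ and its reflection in the $x$-axis. Its support function is even and equals $h$ on $[0,\pi]$, so its upper half has area $E(h)$. This half contains the disjoint sets $S$ and $\{0\le y<n(x)\}$, which gives (1).

The point $z=(x,n(x))$ never lies in $Q_t(S)$. Indeed, if $x\in[x_-,x_+]$ then $z\in S$. If $x>x_+$ then $z\cdot u_t\ge x_+\cos t\ge h(t)-1$, and the case $x<x_-$ is symmetric. So if $(z-c(t))\cdot u_t<0$, then $(z-c(t))\cdot v_t\ge0$, and
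$$x-X(t)=\cos t\;(z-c(t))\cdot u_t-\sin t\;(z-c(t))\cdot v_t<0.$$
This is the contrapositive of (2). ∎

## 3. Completing the quarter turn

**Proposition 2.** *Let $S$ be a moving sofa with $|S|>2.2$. Then either a translate of $S$ is admissible, or some admissible set has strictly larger area.*

*Proof.* **Step 1: the angle exceeds $\pi/3$.** Let $\omega\in\mathbb R$ be the net clockwise rotation during the motion. Then $S$ fits at every angle between $0$ and $\omega$, and it has width at most $1$ in the directions $u_{\pi/2}$ and $u_\omega$.

The horizontal sections of $R_{-\pi/4}L$ have length $\sqrt2$, so $\omega\le-\pi/4$ would give $|S|\le\sqrt2$. If $|\omega|\le\pi/3$, the two width conditions give $|S|\le1/\cos\omega\le2$. Hence $\omega>\pi/3$.

In particular $S$ lies in a horizontal strip and fits at angle $\pi/4$, so it is compact. Its projection is an interval because it is connected. If $\omega\ge\pi/2$, a translate of $S$ is therefore admissible. From now on let $\pi/3<\omega<\pi/2$.

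**Step 2: normalization.** Translate $S$ so that its supporting lines with outer normals $u_\omega$ and $u_{\pi/2}$ meet at $o=(0,1)$. Then $S$ lies in the rhombus
$$P=\{z:\ 0\le(o-z)\cdot u_t\le1\ \text{ for }t=\omega\text{ and }t=\tfrac\pi2\}$$
and touches both sides through $o$. The vertex opposite $o$ is $o'=(-\tau,0)$, where
$$\tau=\tan(\pi/4-\omega/2)\in(0,\,0.27).$$

Reflection in the diagonal $oo'$ preserves $P$ and takes translates of $R_tL$ to translates of $R_{\omega-t}L$. It thus preserves all the properties of $S$ listed so far. So we may assume that at least half of the area of $S$ lies to the left of this diagonal, where $x\le0$. Then $x_-<-1.1$. Also $x_+\ge0$, because $S$ touches the right side of $P$.

**Step 3: the new set.** Let $K$ be the convex hull of $S\cup\{o\}\cup([x_-,x_+]\times\{0\})$, and put
$$S'=K\setminus\bigcup_{0\le t\le\pi/2}Q_t(K).$$
This is a compact subset of $H$ that fits at every angle in $[0,\pi/2]$.

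The added segment lies below points of $S$, so it does not affect the support function on $[0,\pi]$. A point $z\in S$ on the right side of $P$ has $z\cdot u_t\ge o\cdot u_t$ for $t\in[0,\omega]$. A point $z\in S$ on the top side has $z\cdot u_t\ge o\cdot u_t$ for $t\in[\pi/2,\pi]$. Therefore
$$Q_t(K)=Q_t(S)\quad(0\le t\le\omega),\qquad h_K(t)=o\cdot u_t\quad(\omega\le t\le\tfrac\pi2).$$
So $S$ misses $Q_t(K)$ for $t\in[0,\omega]$, and the convex set
$$D=\{z\in P:\ (o-z)\cdot u_t\le1\text{ for all }t\in[\omega,\tfrac\pi2]\}$$
misses $Q_t(K)$ for $t\in[\omega,\pi/2]$.

The set $D$ is $P$ with its corner $o'$ rounded off along the unit circle about $o$. The removed piece is the kite with vertices $o,\ (0,0),\ o',\ o-u_\omega$ minus a circular sector. It lies in $\{-1<x<0\}$, and
$$|P\setminus D|=\tau-\arctan\tau\le\tau^3/3.$$

The leftmost and rightmost points of $S$ therefore lie in $D$. So over each $x\in[x_-,x_+]$, the body $K$ contains both a point of $S$ and, by convexity, a point of $D$. The quadrants are downward closed, so the top point of $K$ over $x$ lies in none of them. Thus $S'$ is admissible, and it contains $S\cap D$.

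**Step 4: the gain.** Let $T$ be the triangle with vertices $(x_-,0)$, $(x_-,\tau)$, $(x_-+\tau,\tau)$. The left side of $P$ lies on the line $y=(-\tau-x)\cot\omega$, and $\cot\omega>2\tau$. For $x\le x_-+\tau$ this line has height greater than $(1.1-2\tau)\,2\tau>\tau$. So $T$ is disjoint from $P$. Moreover $T$ lies in the triangle spanned by $(x_-,0)$, $o'$ and a leftmost point of $S$, so $T\subset K$.

Every $z\in T$ is within distance $1$ of $p=(x_-,1)$, since the three vertices are. Hence for $0\le t\le\pi/2$,
$$z\cdot v_t\ge p\cdot v_t-1\ge h_K(t+\tfrac\pi2)-1 .$$
So $T\subset S'$, and $|S'|\ge|S|-\tau^3/3+\tau^2/2>|S|$. ∎

## 4. Gerver's sofa

Gerver's constants
$$A=0.0944\ldots,\qquad B=1.3992\ldots,\qquad\varphi=0.0391\ldots,\qquad\theta=0.6813\ldots$$
solve the following system (see [G], [R, (1)–(4)], and [T] for a rigorous enclosure):
$$A(\cos\theta-\cos\varphi)-2B\sin\varphi+(\theta-\varphi-1)\cos\theta-\sin\theta+\cos\varphi+\sin\varphi=0,\tag{G1}$$
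$$A(3\sin\theta+\sin\varphi)-2B\cos\varphi+3(\theta-\varphi-1)\sin\theta+3\cos\theta-\sin\varphi+\cos\varphi=0,\tag{G2}$$
$$(A+\tfrac12)\cos\varphi-(B+1)\sin\varphi=\tfrac12,\tag{G3}$$
$$A+\tfrac\pi2-\varphi-\theta=B-\tfrac12(1+A)(\theta-\varphi)-\tfrac14(\theta-\varphi)^2.\tag{G4}$$

Put $\psi=\pi/2-\theta$ and $\bar\varphi=\pi/2-\varphi$. Define
$$a(t)=\begin{cases}(A+\frac12)\cos(\varphi-t)-(B+1)\sin(\varphi-t)-\frac12,&0\le t\le\varphi,\\ A+t-\varphi,&\varphi\le t\le\psi,\\ B-\frac12(1+A)(\bar\varphi-t)-\frac14(\bar\varphi-t)^2,&\psi\le t\le\bar\varphi,\\ (B+1)\cos(t-\bar\varphi)+(A+\frac12)\sin(t-\bar\varphi)-1,&\bar\varphi\le t\le\frac\pi2,\end{cases}$$
and
$$b(t)=a(\tfrac\pi2-t),\qquad\rho=1+b-a',\qquad\sigma=1-\rho.$$
Equation (G3) says that $a(0)=0$, and (G4) says that $a$ is continuous at $\psi$. Differentiation gives, on the four intervals in order,
$$a'=1+b,\quad 1,\quad\tfrac{1+b}2,\quad\tfrac12+b;\qquad\qquad\rho=0,\quad b,\quad\tfrac{1+b}2,\quad\tfrac12. \tag{3}$$
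The values of $\rho$ are summarized by the *balance identity*
$$\rho=b\,\mathbf 1_{(\varphi,\bar\varphi)}+\sigma\,\mathbf 1_{(\psi,\pi/2)}\qquad\text{a.e.} \tag{4}$$

The function $a$ is strictly increasing. So $a,b,\rho\ge0$, and $a\le b$ on $[0,\pi/4]$. Since $b(\psi)=A+\theta-\varphi<1$, we have $\sigma>0$ on $(\psi,\pi/2)$.

**The core.** Define $c_0=(X_0,Y_0)$ on $[0,\pi/2]$ by
$$c_0'=-a\,u_t+b\,v_t,\qquad X_0(\pi/4)=0,\qquad Y_0(0)=0.$$
Then $c_0(\pi/2-t)$ is the mirror image of $c_0(t)$ in the $y$-axis, and
$$X_0'=-a\cos t-b\sin t<0\ \text{ on }(0,\tfrac\pi2),\qquad Y_0'=b\cos t-a\sin t\ge0\ \text{ on }[0,\tfrac\pi4]. \tag{5}$$
The *core* is the arc $c_0([\varphi,\bar\varphi])$.

**The tails.** Let $W=(W_1,W_2)=c_0-a\,v_t$. Then
$$W'=-\sigma v_t=(\sigma\sin t,\,-\sigma\cos t),\qquad W(\psi)=c_0(\varphi). \tag{6}$$
The first identity is immediate. For the second, note that
$$W(\psi)-c_0(\varphi)=\int_\varphi^\psi(b-1)v_t\,dt-Av_\varphi .$$
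If $f$ is a polynomial of degree at most two, then $fv_t$ has the primitive $(f-f'')u_t+f'v_t$. Apply this to $f=b-1$ on $[\varphi,\theta]$ and on $[\theta,\psi]$. With $e=A+\theta-\varphi-1$ we get
$$2\big(W(\psi)-c_0(\varphi)\big)=u_\theta-e\,v_\theta+2e\,u_\psi-2v_\psi-(2B-1)u_\varphi+(1-A)v_\varphi .$$
The two coordinates of this vector are the left sides of (G2) and (G1), so it vanishes.

Thus the *right tail* $W([\psi,\pi/2])$ runs down and to the right from $c_0(\varphi)$ to a point $W(\pi/2)=(w,0)$. Let $n_0$ be the even function whose graph consists of the core, the right tail, its mirror image, and the part $|x|\ge w$ of the $x$-axis. On $[0,\pi/4]$ we have $a(t)\ge t$ and $b\le b(0)\le B+\varphi<\frac32$. Hence
$$0\le n_0\le Y_0(\pi/4)\le\int_0^{\pi/4}\big(\tfrac32\cos t-t\sin t\big)\,dt<1.$$

**The cap.** The arc $W(t)+u_t$, $0\le t\le\pi/2$, has derivative $\rho v_t$ and runs from the $x$-axis to $(w,1)$. Together with its mirror image and two horizontal segments, it bounds a convex body $K_0\supset[-w,w]\times[0,1]$. On $[0,\pi/2]$ the support function of $K_0$ satisfies
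$$h_0(t)=h_0(\pi-t)=1+c_0(t)\cdot u_t,$$
so $c_0$ is the corner path of $K_0$. On that interval $h_0'=c_0\cdot v_t-a$, and therefore
$$h_0+h_0''=\rho,\qquad h_0'(0)=0,\qquad h_0(\pi/2)=1. \tag{7}$$

**Gerver's sofa** is $G=\{(x,y)\in K_0:y\ge n_0(x)\}$. Up to a horizontal translation, $c_0$, $W+u_t$ and $W$ are the curves $\mathbf x$, $\mathbf A$ and $\mathbf B$ of [R], and (3) restates the differential equations given there. The region under $n_0$ lies in $K_0$, so
$$|G|=E(h_0)-\int_{\mathbb R}n_0. \tag{8}$$

## 5. A lower bound for the niche

In this section $S$ is an admissible set with $|S|\ge|G|$, translated horizontally so that $X(\pi/4)=0$. Put
$$\delta=h-h_0,\qquad(\xi,\eta)=c-c_0=\delta(t)\,u_t+\delta(t+\tfrac\pi2)\,v_t .$$
These functions are Lipschitz, and
$$\delta(\pi/2)=\eta(0)=\eta(\pi/2)=\xi(\pi/4)=0.$$

We need only one coarse fact about the corner path.

**Lemma 3.** *$X(t)<X(\varphi)$ for $\pi/4\le t<\pi/2$.*

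*Proof.* Let $x_1=x_+-1.05$. Since $\varphi<0.04$, we have $1.05\cos\varphi-\sin\varphi>1$. Hence
$$x_1\cos\varphi+n(x_1)\sin\varphi<x_+\cos\varphi-1\le h(\varphi)-1,$$
and (2) gives $x_1<X(\varphi)$.

Suppose that $X(t)\ge x_1$ for some $t\in[\pi/4,\pi/2)$, and put $k=\cot t\in(0,1]$. The points $z\in S$ with $(z-c(t))\cdot v_t\ge0$ lie in the intersection of two unit strips, which has area $1/\sin t=\sqrt{1+k^2}$.

Any other point $z=(x,y)$ of $S$ satisfies $(z-c(t))\cdot v_t<0\le(z-c(t))\cdot u_t$. That is,
$$x-X(t)>k\,(y-Y(t))\qquad\text{and}\qquad x-X(t)\ge(Y(t)-y)/k.$$
Hence $x_1+k|y-y_1|\le x\le x_1+1.05$, where $y_1$ is the point of $[0,1]$ nearest to $Y(t)$. As $\int_0^1|y-y_1|\,dy\ge\frac14$, we obtain
$$|S|\le\sqrt{1+k^2}+1.05-k/4 .$$
The right side is convex in $k$, so it is at most $\max(2.05,\ \sqrt2+0.8)<2.215<|G|$. This is a contradiction. ∎

The next lemma takes the place of the injectivity condition. Define
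$$m(t)=\max_{t\le s\le\pi/4}X(s),\qquad\zeta(t)=m(t)-X_0(t)\qquad(\varphi\le t\le\pi/4),$$
and put $\zeta(t)=\zeta(\varphi)$ for $0\le t\le\varphi$. The function $m$ is Lipschitz and nonincreasing, it vanishes at $\pi/4$, and it is locally constant wherever $m\ne X$.

**Lemma 4.** *(a) For each $t\in[0,\pi/4]$ there is $s\in[t,\pi/4]$ with $\zeta(t)=\xi(s)$.*

*(b) We have*
$$\int_0^\infty(n-n_0)\ \ge\ \int_\varphi^{\pi/4}(\xi Y_0'-\eta X_0')+\int_\psi^{\pi/2}\sigma\delta+\int_0^{\pi/4}\zeta\eta'.$$

*Proof.* (a) It is enough to treat $t\ge\varphi$. Choose $r\in[t,\pi/4]$ with $m(t)=X(r)$. Since $X_0$ decreases, $\xi(t)\le\zeta(t)\le\xi(r)$. Now apply the intermediate value theorem.

(b) We split $\int_0^\infty n$ at $x=m(\varphi)$.

*The core.* On $[0,m(\varphi)]$ substitute $x=m(t)$. Wherever $m'\ne0$ we have $m=X$, and so $n(m)\ge Y$ by Lemma 1. Using $m=X_0+\zeta$ and integrating by parts,
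$$\int_0^{m(\varphi)}n\ \ge\ -\int_\varphi^{\pi/4}Ym'\ =\ \int_\varphi^{\pi/4}(\zeta Y'-YX_0')+\zeta(\varphi)Y(\varphi).$$
Insert $Y=Y_0+\eta$. Since $\zeta\ge\xi$ and $Y_0'\ge0$ on $[\varphi,\pi/4]$, we have $\zeta Y_0'\ge\xi Y_0'$ there. Also $\zeta(\varphi)\eta(\varphi)=\int_0^\varphi\zeta\eta'$. Therefore
$$\int_0^{m(\varphi)}n\ \ge\ \int_0^{X_0(\varphi)}n_0+\int_\varphi^{\pi/4}(\xi Y_0'-\eta X_0')+\int_0^{\pi/4}\zeta\eta'+\zeta(\varphi)Y_0(\varphi). \tag{9}$$

*The tail.* For $\psi<t<\pi/2$ put $x(t)=W_1(t)+\zeta(\varphi)$. By (6) and Lemma 3,
$$x(t)\ge X_0(\varphi)+\zeta(\varphi)=m(\varphi)\ge X(\varphi)>X(t).$$
So (2) applies at $x(t)$. Since $W(t)\cdot u_t=h_0(t)-1$, it reads
$$n(x(t))\sin t\ \ge\ W_2(t)\sin t+\delta(t)-\zeta(\varphi)\cos t. \tag{10}$$
Multiplying by $\sigma>0$ and using (6) gives
$$n(x)\,x'\ge W_2W_1'+\sigma\delta+\zeta(\varphi)W_2'.$$
Integrate over $[\psi,\pi/2]$, where $W_2$ falls from $Y_0(\varphi)$ to $0$. As $n\ge0$,
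$$\int_{m(\varphi)}^\infty n\ \ge\ \int_{X_0(\varphi)}^\infty n_0+\int_\psi^{\pi/2}\sigma\delta-\zeta(\varphi)Y_0(\varphi). \tag{11}$$
The sum of (9) and (11) is (b). ∎

The mirror image $S^*$ of $S$ in the $y$-axis satisfies the same hypotheses. Its data are
$$n^*(x)=n(-x),\qquad\delta^*(t)=\delta(\pi-t),\qquad\xi^*(t)=-\xi(\tfrac\pi2-t),\qquad\eta^*(t)=\eta(\tfrac\pi2-t).$$
Let $\zeta^*$ be the function $\zeta$ formed for $S^*$, and extend $\zeta$ to $[\pi/4,\pi/2]$ by $\zeta(t)=-\zeta^*(\pi/2-t)$. Adding Lemma 4(b) for $S$ and for $S^*$ gives
$$\int_{\mathbb R}(n-n_0)\ \ge\ \int_\varphi^{\bar\varphi}(\xi Y_0'-\eta X_0')+\int_\psi^{\pi/2}\sigma\,(\delta+\delta^*)+\int_0^{\pi/2}\zeta\eta'.$$
In the frame $(u_t,v_t)$, the determinant $\xi Y_0'-\eta X_0'$ equals $b(t)\delta(t)+a(t)\delta(t+\pi/2)$. Substituting $t\mapsto\pi/2-t$ in its second term turns the first integral into $\int_\varphi^{\bar\varphi}b\,(\delta+\delta^*)$. The balance identity (4) now yields
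$$\int_{\mathbb R}(n-n_0)\ \ge\ \int_0^{\pi/2}\rho\,(\delta+\delta^*)+\int_0^{\pi/2}\zeta\eta'. \tag{12}$$

## 6. Proof of the theorem

Keep $S$ as in Section 5. We show that $|S|=|G|$, and then that $S=G$.

**The cap.** Expand the quadratic form $E$:
$$E(h)=E(h_0)+\int_0^\pi(h_0\delta-h_0'\delta')+E(\delta).$$
Integrate the middle term by parts on each half of $[0,\pi]$. By (7), the symmetry of $h_0$ and $\delta(\pi/2)=0$, it equals $\int_0^{\pi/2}\rho\,(\delta+\delta^*)$.

For the last term write $d=(\xi,\eta)$, so that $\delta(t)=d\cdot u_t$ and $\delta(t+\pi/2)=d\cdot v_t$. Then
$$\delta'(t)=d'\cdot u_t+d\cdot v_t,\qquad\delta'(t+\tfrac\pi2)=d'\cdot v_t-d\cdot u_t .$$
The squares of these derivatives add up to $|d'|^2+|d|^2-2(\xi\eta'-\eta\xi')$. Hence
$$E(\delta)=\int_0^{\pi/2}\big(\xi\eta'-\eta\xi'-\tfrac12|d'|^2\big).$$
Since $\eta$ vanishes at both ends, $-\int\eta\xi'=\int\xi\eta'$, and so
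$$E(h)-E(h_0)=\int_0^{\pi/2}\rho\,(\delta+\delta^*)+\int_0^{\pi/2}\big(2\xi\eta'-\tfrac12\xi'^2-\tfrac12\eta'^2\big). \tag{13}$$

**Cap minus niche.** Subtract (12) from (13). The terms containing $\rho$ cancel. Using (1) and (8) and completing the square, we get
$$|S|-|G|\ \le\ -\frac12\int_0^{\pi/2}(\eta'-2\xi+\zeta)^2-\frac12\int_0^{\pi/2}\Big(\xi'^2-(2\xi-\zeta)^2\Big). \tag{14}$$

**Wirtinger's inequality.** For $0\le t\le\pi/4$ let $M(t)=\int_t^{\pi/4}|\xi'|$. Take $s$ as in Lemma 4(a). Since $\xi(\pi/4)=0$,
$$|2\xi(t)-\zeta(t)|\le2|\xi(t)-\xi(s)|+|\xi(s)|\le2M(t)-M(s)\le2M(t). \tag{15}$$
Consequently
$$\int_0^{\pi/4}\Big(\xi'^2-(2\xi-\zeta)^2\Big)\ \ge\ \int_0^{\pi/4}(M'^2-4M^2)\ =\ \int_0^{\pi/4}(M'+2M\tan2t)^2\ \ge\ 0. \tag{16}$$
The equality holds because the two integrands differ by the derivative of $2M^2\tan2t$. This function vanishes at $0$, and it tends to $0$ at $\pi/4$ because $M(t)=O(\pi/4-t)$.

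The same argument for $S^*$ covers $[\pi/4,\pi/2]$. So (14) gives $|S|\le|G|$.

Thus no admissible set has area greater than $|G|$. By Proposition 2, **every moving sofa has area at most $|G|$.**

**Equality.** By Proposition 2 and the bound just proved, a moving sofa of area $|G|$ has an admissible translate $S$. Normalize it as in Section 5. Then both integrals in (14) vanish, and equality holds throughout (16).

Hence $M=\mu\cos2t$ for a constant $\mu$, and by continuity $|2\xi-\zeta|=2M$ on all of $[0,\pi/4]$. In (15) this forces $M(s)=0$, so $\zeta(t)=\xi(s)=0$ for every $t\in[0,\pi/4]$.

Thus $m=X_0$ is strictly decreasing. Since $m$ is locally constant wherever $m\ne X$, we get $X=m=X_0$ on $[\varphi,\pi/4]$. So $M(\varphi)=0$, whence $\mu=0$ and $\xi=0$ on $[0,\pi/4]$. Likewise $\xi=\zeta=0$ on $[\pi/4,\pi/2]$. The first integral in (14) then gives $\eta=0$.

It follows that $h=h_0$ on $[0,\pi]$, so $S\subset K_0$. The inequalities $n(X)\ge Y$ and (10), for $S$ and $S^*$, now say that $n\ge n_0$. So $S\subset G$. Finally, $S$ is closed, $|S|=|G|$, and $G$ is the closure of its interior. Therefore $S=G$. ∎

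## Appendix. Gerver's sofa moves around the corner

The division into cases below is the same as in [T]. The one delicate inequality, (17), is proved here by a sign-change argument in place of interval arithmetic.

We claim that the graph of $n_0$ misses $Q_t=Q_t(K_0)$ for every $t\in[0,\pi/2]$. Reflection in the $y$-axis exchanges $Q_t$ and $Q_{\pi/2-t}$. So it is enough to treat the right tail, the half-axis to its right, and the core points $c_0(s)$ with $s\le t$.

**The tail, for $t\ge\varphi$.** We show that
$$F(s,t):=(W(s)-c_0(t))\cdot u_t=\int_t^s\sigma(r)\sin(r-t)\,dr\ \ge\ 0\qquad(\psi\le s\le\tfrac\pi2,\ \ \varphi\le t\le\tfrac\pi2). \tag{17}$$
The integral formula follows from (6). If $t\ge\psi$, the inequality holds because $\sigma>0$ on $(\psi,\pi/2)$.

If $t<\psi$, the same fact gives $F(s,t)\ge F(\psi,t)$. On $(\varphi,\psi)$ the function $\sigma=1-b$ increases and changes sign at one point $r_0$. The function
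$$\lambda(r)=\frac{\max(\sin(r-t),0)}{\sin(r-\varphi)}$$
is nondecreasing there. Since $F(\psi,\varphi)=0$ by (6),
$$F(\psi,t)=F(\psi,t)-\lambda(r_0)F(\psi,\varphi)=\int_\varphi^\psi\sigma(r)\big(\lambda(r)-\lambda(r_0)\big)\sin(r-\varphi)\,dr\ \ge\ 0 .$$
This proves (17). So for $t\ge\varphi$, every point $z$ of the right tail satisfies $(z-c_0(t))\cdot u_t\ge0$. The same then holds on the half-axis to the right of $W(\pi/2)$.

**The tail, for $t<\varphi$.** For $0\le r\le\varphi$ we have $a(r)\le b(r)$ and $\psi-r>\pi/4$. Hence
$$c_0'(r)\cdot u_\psi=b(r)\sin(\psi-r)-a(r)\cos(\psi-r)\ge0.$$
For $z$ on the right tail or the half-axis, the previous case at angle $\psi$ now gives
$$z\cdot u_\psi\ge W(\psi)\cdot u_\psi=c_0(\varphi)\cdot u_\psi\ge c_0(t)\cdot u_\psi.$$
Since $u_\psi$ is a positive combination of $u_t$ and $v_t$, we conclude that $z\notin Q_t$.

**The core.** For $\varphi\le s\le t$ let $g(s)=(c_0(s)-c_0(t))\cdot u_t$. Its derivative $b(s)\sin(t-s)-a(s)\cos(t-s)$ decreases in $s$, so $g$ is concave. Also $g(t)=0$ and $g(\varphi)=F(\psi,t)\ge0$. Hence $g\ge0$, and $c_0(s)\notin Q_t$.

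This proves the claim. The quadrants are downward closed, so they miss $G$, and $G\subset c_0(t)+R_tL$ for $0\le t\le\pi/2$. The maps $z\mapsto R_{-t}(z-c_0(t))$ therefore move $G$ inside $L$. Because $G\subset H$ and $Y_0(0)=Y_0(\pi/2)=0$, the motion starts in the horizontal arm and ends in the vertical arm.

Finally, $G$ is closed. It is connected because each of its points is joined to the upper boundary of $K_0$ by a vertical segment in $G$, and that boundary lies in $G$. ∎
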